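# Explicit exactly t-wise independent permutations and combinatorial designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuperberg, Lovett and Peled proved that there exist sets of $n^{O(t)}$ permutations of $[n]$ that act exactly uniformly on $t$-tuples, and simple $t$-designs on $v$ points with $(ev/t)^{O(t)}$ blocks of any prescribed size. Their proof gives no efficient algorithm. We construct both objects, for all parameters, in deterministic time polynomial in these size bounds. For $t\le n^{1/100}$, each permutation and its inverse can be evaluated from its $O(t\log n)$-bit index in time $\mathrm{poly}(t,\log n)$.

## 1. Introduction

Let $X_t$ be the set of $t$-tuples of distinct elements of $[n]$, and let $(n)_t=|X_t|$. A random permutation $\pi\in S_n$ is *$t$-wise uniform* if $\pi x$ is uniform on $X_t$ for every $x\in X_t$. A set of permutations is $t$-wise uniform if its uniformly random element is. Such a set has at least $(n)_t$ elements.

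A *simple $t$-$(v,k,\lambda)$ design* is a nonempty set of $k$-subsets of $[v]$, called blocks, such that every $t$-subset lies in exactly $\lambda$ blocks. If $v\ge k+t$, it has at least $\binom v{\lfloor t/2\rfloor}$ blocks (Ray-Chaudhuri and Wilson; see [KLP]).

### Previous results

For $t\le3$, cyclic, affine and Möbius groups give small $t$-wise uniform sets. For $t\ge4$ and $n\ge25$, no subgroup other than $A_n$ and $S_n$ is $t$-wise uniform. Kaplan, Naor and Reingold [KNR] posed the problem of finding explicit small sets. The best results I know of are the following.

* **Existence.** Kuperberg, Lovett and Peled [KLP] proved that $t$-wise uniform sets of size $n^{O(t)}$, simple designs of size $(ev/t)^{O(t)}$, and near-optimal orthogonal arrays exist. They left efficient construction open. Harvey and Sahami [HS] solved the case of orthogonal arrays.
* **Explicit permutations.** Finucane, Peled and Yaari [FPY] obtained size $t^{2n}$ when $n$ and $t+1$ are powers of two. No explicit set of size subexponential in $n$ was known, even for $t=4$.
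* **Approximate or weighted families.** Approximately uniform families of size $\mathrm{poly}(n^t/\varepsilon)$ are explicit [KNR, Ka, OSP]. Alon and Lovett [AL] showed that sufficiently accurate families support exact distributions with *nonuniform* weights. Du, Cheng and Ma [DCM] recently used reweighting for unitary designs; sampling their weights takes time exponential in the number of qubits.
* **Designs with small blocks.** The existence theorems of Keevash and of Glock, Kühn, Lo and Osthus reach $\lambda=1$, but require $k$ to be fixed or to grow very slowly (see [KLP, §1.2]).

### New results

All implied constants are absolute, logarithms are binary, and $n\ge 2$.

**Theorem 1.** Given $1\le t\le n$, a deterministic algorithm outputs a $t$-wise uniform subset of $S_n$ of size $n^{O(t)}$ in time $n^{O(t)}$.

**Theorem 2.** For $1\le t\le n^{1/100}$ there are $M\le n^{O(t)}$ distinct permutations $\pi_1,\dots,\pi_M\in S_n$ forming a $t$-wise uniform set. The values $M$, $\pi_\sigma(x)$ and $\pi_\sigma^{-1}(x)$ are computable from $(n,t,\sigma,x)$ in deterministic time $\mathrm{poly}(t,\log n)$.

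**Theorem 3.** Given $1\le t\le k\le v$, a deterministic algorithm outputs a simple $t$-$(v,k,\lambda)$ design, for some $\lambda$, with $(ev/t)^{O(t)}$ blocks in time $(ev/t)^{O(t)}$.

These objects have no error, no weights and no repeated elements. Theorems 1 and 3 make the two remaining existence theorems of [KLP] constructive. Theorem 2 is the analogue for permutations of hashing by polynomials of degree less than $t$, and its seed length is optimal up to a constant factor. I do not obtain such fast evaluation for all $t\le n$, and the constants in the exponents are not optimized.

### Method

The starting point is the idea of O'Donnell, Servedio and Paredes [OSP]. A weak spectral gap can be amplified, by derandomized products, to error $n^{-Ct}$ while the family keeps size $n^{O(t)}$.

We show that so small an error can be removed entirely. We sample from the approximate family, propose a small move, and accept it with probability close to $1/2$. The bias of this one coin cancels all the errors at once. As in Wilson's and Graver–Jurkat's work on designs, the construction uses a signed solution of the design equations.

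For Theorem 2 the bias must be computed quickly, and a spectral bound no longer suffices. We instead amplify an exact representation of the error as an average of small, efficiently computable terms.

## 2. General tools

A *list* is a finite indexed family, with repetitions allowed, carrying the uniform distribution on its indices (*seeds*). We use without comment that $t$-wise uniformity implies $s$-wise uniformity for $s\le t$. It is also preserved by inversion and by composition with an independent permutation.

### 2.1 Amplification

We use the following theorem of [OSP, §6], which extends derandomized squaring [RV]. Given a sufficiently large power of two $c$, and $\delta,\varepsilon\in(0,1)$, one can compute in time $\mathrm{poly}(c/\delta\varepsilon)$ a list of words in $c$ symbols and their inverses with the following property. Whenever unitaries $U_1,\dots,U_c$ satisfy $\|\mathbb E_iU_i\|\le1-\delta$, the average of the words evaluated at the $U_i$ has operator norm at most $\varepsilon$.

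**Lemma 4.** In time $\mathrm{poly}(n/\varepsilon)$ one can compute a list $G$ in $S_n$ such that, for every transitive $S_n$-set $X$ and all $x,y\in X$,
$$\Big|\Pr_{\gamma\in G}[\gamma x=y]-1/|X|\Big|\le\varepsilon .$$

*Proof.* Pad the list of all transpositions with identities to length $c=O(n^2)$, where $c\ge n^2$ is a power of two. At least half the entries are identities, so their average on $\mathbb R^X$ is positive semidefinite.

Let $f$ be a unit vector orthogonal to the constants. Then $\mathbb E_{g\in S_n}\|gf-f\|^2=2$. Every $g$ is a product of fewer than $n$ transpositions, so some transposition $\tau$ has $\|\tau f-f\|\ge\sqrt2/n$. Equivalently, $\langle f,\tau f\rangle\le1-n^{-2}$. Apply the cited theorem on the complement of the constants, with $\delta=1/(cn^2)$. ∎

### 2.2 Exact correction by one coin

Let $\Omega$ be a finite set and let $V\subseteq\mathbb R^\Omega$ be a subspace containing the constants. Let $K$ be its reproducing kernel. Thus $K$ is symmetric, $K(u,\cdot)\in V$, and
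$$f(u)=\mathbb E_{g\in\Omega}K(u,g)f(g)\qquad(f\in V).$$

Suppose we have *moves* $h\mapsto i\cdot h$ on $\Omega$, indexed by a finite set $I$. Suppose also that real weights $w(i)$, possibly negative, satisfy
$$\mathbb E_{i\in I}\,w(i)F(i\cdot h)=\mathbb E_\Omega F \tag{1}$$
for every $h\in\Omega$ and every product $F$ of two functions in $V$.

**Lemma 5.** Let $h$ be a random element of $\Omega$. Let $u$ equal $h$ or $i\cdot h$ with probability $1/2$ each, where $i\in I$ is independent and uniform. Put
$$e(g)=\mathbb E_uK(u,g)-1 .$$
Suppose that $e(g)=\mathbb E_r\hat e(g,r)$ for all $g$, and that $|w(i)\hat e(g,r)|\le1/2$ always. Sample $h,i,r$ independently. Output $i\cdot h$ with probability
$$\tfrac12-w(i)\,\hat e(i\cdot h,r),$$
and otherwise output $h$. Then the output $o$ satisfies $\mathbb Ef(o)=\mathbb E_\Omega f$ for all $f\in V$.

*Proof.* We have $e\in V$, $\mathbb E_\Omega e=0$, and $\mathbb E_\Omega[ef]=\mathbb Ef(u)-\mathbb E_\Omega f$. Applying (1) to $F=e\cdot(f-f(h))$ gives
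$$\begin{aligned}
\mathbb Ef(o)&=\mathbb Ef(u)-\mathbb E_h\mathbb E_i\,w(i)\,e(i\cdot h)\big(f(i\cdot h)-f(h)\big)\\
&=\mathbb Ef(u)-\mathbb E_h\mathbb E_{g\in\Omega}\,e(g)\big(f(g)-f(h)\big)=\mathbb E_\Omega f .\qquad\blacksquare
\end{aligned}$$

If all acceptance probabilities are multiples of $1/N$, the coin can be implemented by a uniform element of $[N]$. A list for $h$, together with a uniform $r$, then gives a list for $o$.

### 2.3 Removing repetitions

**Lemma 6.** Let $q$ be prime, let $\kappa\le a$, and suppose $q^\kappa>\sum_{j<t}\binom ajq^j$. In time $\mathrm{poly}(a,q^\kappa)$ one can find a $\kappa$-dimensional code in $\mathbb F_q^a$ such that, on each coset, any set of at most $t$ coordinates is independent and uniform. The vectors vanishing on the first $\kappa$ coordinates represent the distinct cosets.

*Proof.* This is the Gilbert–Varshamov argument. Start a generator matrix with the $\kappa$ unit columns. Repeatedly add a column that is not a combination of fewer than $t$ earlier columns. ∎

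**Lemma 7.** Suppose that for each $\sigma\in[M]$ we are given $MQ$ pairwise disjoint $Q$-element sets, called its candidates. Then a greedy algorithm chooses one candidate for each $\sigma$ so that the chosen sets are pairwise disjoint.

*Proof.* Earlier choices cover fewer than $MQ$ elements. Each covered element excludes at most one candidate for $\sigma$. ∎

## 3. Proof of Theorem 1

Assume for now that $2t\le n$. Take $\Omega=S_n$ and $V=V_t$, where $V_j$ is spanned by the functions $g\mapsto\mathbf 1[gx=y]$ with $x,y\in X_j$. Products of two functions in $V_t$ lie in $V_{2t}$. In this section and the next, *efficient* means computable in deterministic time $\mathrm{poly}(t,\log n)$.

### 3.1 The moves

Let $\ell(g)$ be $n$ minus the number of cycles of $g$. Every permutation is uniquely a product
$$(a_1\,b_1)\cdots(a_j\,b_j)\qquad\text{with } a_l<b_l \text{ and } b_1<\dots<b_j,$$
and then $j=\ell(g)$. In particular, $\sum_{g\in S_n}z^{\ell(g)}=\prod_{i=0}^{n-1}(1+iz)$.

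Put $T=2t$ and define
$$P(z)=\prod_{i=0}^{n-T-1}(1+iz),\qquad \omega_j=[z^{T-j}]\frac1{(1-z)P(z)},$$
with $\omega_j=0$ for $j>T$.

**Lemma 8.** For all $x,y\in X_T$, we have $\sum_{g:\,gx=y}\omega_{\ell(g)}=1$.

*Proof.* The arcs $x_i\to y_i$ divide $[n]$ into some number $c$ of cycles and exactly $n-T$ paths, counting isolated points as paths. Permutations containing these arcs correspond to permutations of the paths, with $c$ additional cycles. Hence $\sum_{gx=y}z^{\ell(g)}=z^{T-c}P(z)$. The required sum is therefore $[z^T]\,z^{T-c}/(1-z)=1$. ∎

Up to sign, the coefficients of $1/P$ are the complete symmetric polynomials in $0,\dots,n-T-1$. So the $\omega_j$ are integers of absolute value at most $n^{2T}$. They are efficient, by Newton's identities and the formulas for sums of powers.

Let $I=([n]^2)^T$. For $i\in I$, let $\tau_i$ be the product of the corresponding transpositions, reading $(a,a)$ as the identity. Put $i\cdot h=\tau_ih$.

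If $i$ is a factorization of the above form of length $j$, followed by pairs $(1,1)$, put $w(i)=|I|\omega_j/(n)_T$. Otherwise put $w(i)=0$. Since $V_T$ is invariant under translation, Lemma 8 gives (1).

### 3.2 The kernel

**Lemma 9.** There is an expansion
$$K(u,g)=\sum_{j\in J}c_j\,\mathbf 1[uy_j=gx_j],$$
where $|J|\le n^{O(t)}$, $x_j,y_j\in X_t$, and the $c_j$ are integers with $|c_j|\le n^t$. The map $j\mapsto(c_j,x_j,y_j)$ is efficient.

*Proof.* We use standard facts from [JK]. By Young's rule, $V_t$ is spanned by the matrix coefficients of the irreducible representations $\lambda\vdash n$ with $\lambda_1\ge n-t$. By Schur orthogonality,
$$K(u,g)=\sum_{\lambda_1\ge n-t}d_\lambda\,\chi_\lambda(u^{-1}g).$$
Each dimension $d_\lambda\le n^t$ is efficient by the hook formula, after cancelling the tail of the first row.

These $\lambda$ have at most $t+1$ parts, and the determinantal formula reads
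$$\chi_\lambda=\sum_{\nu\in S_{t+1}}\operatorname{sgn}(\nu)\,\xi_\alpha,\qquad \alpha_l=\lambda_l-l+\nu(l).$$
Here $\xi_\alpha(g)$ counts the $g$-invariant colourings of $[n]$ with $\alpha_l$ points of colour $l$. It is zero if some $\alpha_l<0$.

Since $\alpha_1\ge n-t$, at most $t$ points have a colour other than $1$. List these points in order, and pad with the smallest remaining points to obtain $x\in X_t$. The indicator that the colouring is $g$-invariant is $\sum_y\mathbf 1[gx=y]$. The sum is over those $y\in X_t$ for which $y_l$ has the colour of $x_l$ whenever that colour is not $1$.

The data $(\lambda,\nu,\text{colouring},y)$ have a canonical encoding in $O(t\log n)$ bits. Let $J$ be the set of all strings of that length. Give valid encodings the coefficient $\operatorname{sgn}(\nu)d_\lambda$, and all other strings the coefficient $0$. ∎

**Proposition 10.** There is an integer constant $C_0$ with the following property. Let $\mathcal H$ be a list in $S_n$, and suppose that for all $x,y\in X_t$,
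$$\Delta(x,y):=\Pr_{h\in\mathcal H}[hx=y]-\frac1{(n)_t}=\mathbb E_{r\in R}\hat\Delta(x,y,r).$$
Suppose that $\hat\Delta$ takes values in $\Lambda^{-1}\mathbb Z$ and that $|\hat\Delta|\le n^{-C_0t}$.

Then there is a $t$-wise uniform list of size at most $|\mathcal H|\,|R|\,\Lambda\,n^{O(t)}$. Each member is $\tau h$, where $h\in\mathcal H$ is indexed by part of the seed and $\tau$ is a product of at most $2t$ transpositions. Finding $\tau$ takes one evaluation of $\hat\Delta$, $t$ evaluations of $h$, and $\mathrm{poly}(t,\log n,\log\Lambda)$ further time.

*Proof.* In Lemma 5 we have $u=\tau'h$, where $\tau'$ is the identity or a random $\tau_i$, with probability $1/2$ each. Averaging Lemma 9 over a uniform $u\in S_n$ gives $\sum_jc_j/(n)_t=1$. Therefore
$$e(g)=\mathbb E_{j,\tau',r}\Big[\,|J|\,c_j\,\hat\Delta\big(y_j,\tau'^{-1}gx_j,r\big)\Big].$$
Take the bracketed expression as $\hat e$. Then $|w\hat e|\le n^{O(t)-C_0t}\le1/2$ if $C_0$ is large enough. All acceptance probabilities are multiples of $1/(2\Lambda(n)_{2t})$. Apply Lemma 5. ∎

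Take $\mathcal H=G$ from Lemma 4, with $\varepsilon=n^{-C_0t}$. Compute $\hat\Delta=\Delta$ by enumeration, so that $|R|=1$ and $\Lambda=|G|(n)_t$. In time $n^{O(t)}$ we obtain a $t$-wise uniform list $h_1,\dots,h_M$ with $M\le n^{O(t)}$.

### 3.3 From a list to a set

Let $c_0\in(0,1/2)$ be a small constant. If $t>c_0n$, output all of $S_n$, which has size at most $n^{t/c_0}$. So assume $t\le c_0n$.

Choose $W=2^d\in(n/2,n]$ and identify $W$ of the points with $\{0,1\}^d$. The *butterfly network* on these points has $d$ layers. Layer $j$ has one switch for each pair of points differing only in coordinate $j$, and one bit determines whether that pair is swapped. All other points are fixed.

Let $\beta_b$ be the permutation computed by the first $l$ layers with switch bits $b$. The path of a point is determined by its endpoints, so $b\mapsto\beta_b$ is injective.

Lemma 6 gives a binary code $\mathcal C$ of length $W/2$ and dimension $\kappa$, with $2^\kappa\le2(en/t)^t$. If $c_0$ is small enough, then
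$$\kappa\le n/16\qquad\text{and}\qquad l:=\lceil8(\log M)/n\rceil\le d .$$
The code $\mathcal C^l$ has size $Q=2^{l\kappa}\le2^\kappa\sqrt M$. Its number of cosets is
$$2^{l(W/2-\kappa)}\ge2^{ln/8}Q\ge MQ .$$

Use $MQ$ of these cosets $A$ to form candidates $\{h_\sigma\beta_b:b\in A\}$, and apply Lemma 7. A $t$-tuple meets at most $t$ switches in each layer, and the layers are independent. So the law of $\beta_bx$ for $b\in A$ is the same as for fully random bits.

The disjoint union of the chosen candidates therefore acts on $t$-tuples as $h\beta$ does, with $\beta$ independent of $h$. It is a $t$-wise uniform set of size $MQ\le n^{O(t)}$, computed in time $n^{O(t)}$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

Assume that $t\le n^{1/100}$ and that $n$ exceeds a sufficiently large constant. For smaller $n$, use $S_n$.

An *estimator* for a function $F$ is an exact representation
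$$F(z)=\mathbb E_{r\in[R]}\hat F(z,r),$$
where $\hat F$ is efficient and takes values in $\Lambda^{-1}\mathbb Z$. The integers $R,\Lambda\le n^{O(t)}$ must be efficient and independent of $z$. The *bound* of the estimator is any upper bound on $|\hat F|$.

Using independent seeds, we may add or multiply a constant number of estimators, and their bounds add or multiply. We may also average over an efficiently indexed parameter with $n^{O(t)}$ values, which preserves the bound. Summing over that parameter multiplies the bound by the number of values.

Put $s=\lfloor t/3\rfloor$. Let $U$ be the span of the functions on $X_t$ that depend on at most $s$ coordinates. Call an $X_t\times X_t$ matrix *low* if all its rows lie in $U$.

For a random permutation $\varphi$, write $P_\varphi(x,y)=\Pr[\varphi x=y]$. If $L$ is low, then $AL$ is low for every matrix $A$. Also $LP_\varphi$ is low, because $U$ is $S_n$-invariant.

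**Proposition 11.** For each integer constant $C\ge1$ there is a list of $n^{O(t)}$ permutations $\varphi$, efficiently evaluable in both directions, such that
$$P_\varphi=L+\Gamma,$$
where $L$ is low and $\Gamma$ has an estimator with bound $n^{-Ct}$. The implied constants may depend on $C$.

We prove this in §§4.1–4.4. The construction places two Feistel rounds between two scrambling permutations, as in Naor and Reingold [NR].

### 4.1 Hashing to an arbitrary range

For $2\le q\le n$, we need an efficient list of $n^{O(t)}$ functions $\mathbb Z_q\to\mathbb Z_q$ whose values are uniform and $t$-wise independent. The following variant of [HS] avoids searching for a prime.

Fields of characteristic two can be constructed in deterministic polynomial time (Shoup), and roots of polynomials over them can be found in deterministic polynomial time (Berlekamp). Embed the domain, as a set, in such a field $\mathbb F$ with $q\le|\mathbb F|<2q$.

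Choose uniform polynomials $f_1,f_2$ of degree less than $t$, and uniform $r_1,\dots,r_t\in\mathbb Z_q$. On input $a$, read the pair $(f_1(a)-a^t,\,f_2(a))$ as a two-digit integer $N(a)$ in base $|\mathbb F|$, with the field's zero read as the digit $0$.

* If $N(a)\ge(|\mathbb F|^2\bmod q)$, output $N(a)\bmod q$.
* Otherwise the leading digit is zero, so $a$ is a root of $X^t-f_1$. If it is the $j$th root in order, output $r_j$.

The $N(a)$ are uniform and $t$-wise independent. In the first case $N(a)$ ranges over an interval whose length is divisible by $q$. In the second case distinct inputs use distinct $r_j$. Hence the outputs are uniform and $t$-wise independent.

### 4.2 Scrambling

Let $W=2^d\in(n/2,n]$. Let $\beta$ apply a full butterfly to the first $W$ points, and then another to the last $W$ points. For now all switch bits are independent and uniform. Put $B=n^tP_\beta$.

**Lemma 12.** $B$ has an estimator with bound $4^t(t!)^2$.

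*Proof.* In one butterfly, prescribe the images of $j$ points. This determines their paths. The probability of these images is efficient, and it is either $0$ or $2^cW^{-j}$, where $c$ counts the switches shared by two paths.

When the probability is nonzero, $2^c\le j!$. Indeed, suppose the first layer sends $j_0$ and $j_1$ paths into the two sub-butterflies. That layer has at most $\min(j_0,j_1)$ shared switches, and $2^{\min(j_0,j_1)}\le\binom j{j_0}$. The claim follows by induction.

Now write $P_\beta(x,y)=\sum_zP_1(x,z)P_2(z,y)$ for the two butterflies. If $x_i$ is outside the first window, $z_i=x_i$ is forced. Otherwise, if $y_i$ is outside the second window, $z_i=y_i$ is forced. Call the other coordinates *free*, and let $f$ be their number.

Sample the free coordinates uniformly from $[n]$ and output
$$n^{t+f}P_1(x,z)P_2(z,y),$$
or $0$ if $z$ has repeated entries. The mean is $B(x,y)$, and the denominator divides $W^{2t}$.

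The two windows cover $[n]$. So, in a nonzero term, every coordinate passes through at least one butterfly, and every free coordinate passes through both. Since $n/W<2$, the output is at most $4^t(t!)^2$. ∎

### 4.3 An explicit initial gap

Let $q=\lfloor\sqrt n\rfloor$ and identify the first $q^2$ points with the *square* $\mathbb Z_q^2$. At most $2q$ points lie outside it. With independent functions $f,g$ from §4.1, define
$$\psi_1(a,b)=(a+f(b),\,b),\qquad\psi_2(a,b)=(a,\,b+g(a)).$$
Both maps fix the outside points. Let $\psi=\psi_2\psi_1$. Let $\theta$ apply a copy of $\beta$, then $\psi$, then another copy of $\beta$, all independent.

**Lemma 13.** $P_\theta=L_1+\Gamma_1$, where $L_1$ is low and $n^t\Gamma_1$ has an estimator with bound $n^{-t/100}$.

*Proof.* Let $\mu$ be the law of $(x,\psi x)$ for uniform $x\in[n]^t$, with repetitions allowed. Thus $P_\psi=n^t\mu$ on $X_t\times X_t$. The middle tuple $z=\psi_1x$ is uniform on $[n]^t$ and independent of $(f,g)$.

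*A coupling.* Sample $z\in[n]^t$ and $\alpha,\alpha'\in\mathbb Z_q^t$ uniformly and independently. For each $A\subseteq[t]$, define $(x^A,y^A)$ as follows.

* Suppose $z_i=(a,b)$ is in the square. Put $x_i^A=(a-\alpha_j,\,b)$ and $y_i^A=(a,\,b+\alpha'_{j'})$. If $i\notin A$, take $j=j'=i$. If $i\in A$, let $j$ be the least index in $A$ whose middle point is in the square with second coordinate $b$. Define $j'$ likewise using first coordinate $a$.
* Suppose $z_i$ is outside the square. Put $y_i^A=z_i$. Put $x_i^A=z_i$ if $i\in A$, and $x_i^A=(\alpha_i,\alpha_i')$ otherwise.

Let $\mu_A$ be the law of $(x^A,y^A)$. By $t$-wise independence of $f$ and $g$, we have $\mu_{[t]}=\mu$.

For $i\notin A$, the pair $(x_i^A,y_i^A)$ is uniform on $\mathbb Z_q^2\times[n]$ and independent of all the other pairs. So, for fixed $x$, the value $\mu_A(x,y)$ depends only on the coordinates of $y$ in $A$.

Möbius inversion gives
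$$\mu=\sum_{S\subseteq[t]}\sum_{A\subseteq S}(-1)^{|S\setminus A|}\mu_A .$$
The terms with $|S|\le s$ restrict to low matrices, and they remain low in the product $P_\theta=P_\beta P_\psi P_\beta$. Let $\Gamma_1$ be the contribution of the other terms. Extending $B$ by zero to tuples with repetitions, we get
$$n^t\Gamma_1(x,y)=\mathbb E_{z,\alpha,\alpha'}\sum_{|S|>s}\sum_{A\subseteq S}(-1)^{|S\setminus A|}B(x,x^A)\,B(y^A,y). \tag{2}$$

*Cancellation.* Call $i$ *isolated* if $z_i$ is in the square and shares neither its row nor its column with another $z_j$. Adding an isolated index to $A$, or removing it, leaves $(x^A,y^A)$ unchanged. So the inner sum in (2) vanishes whenever $S$ contains an isolated index.

Call $i$ *predictable* if $z_i$ is outside the square, or shares a row or column with an earlier $z_j$. An index that is neither isolated nor predictable is first in its row and in its column, and shares one of them with a later, predictable index. Each predictable index is charged in this way at most twice.

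Thus at least a third of the non-isolated indices are predictable. The double sum in (2) therefore vanishes unless $z$ has at least
$$p:=\lceil(s+1)/3\rceil\ge t/9$$
predictable indices.

*Sampling the surviving tuples.* Given $z_1,\dots,z_{i-1}$, the values that make $i$ predictable lie in an efficiently indexed list of length $2tq$. The list consists of the outside points and the rows and columns of the earlier points, with padding. Encode a surviving $z$ by:

1. the set of its first $p$ predictable indices;
2. the first position of each corresponding $z_i$ in its list;
3. its other $t-p$ entries.

There are $2^t(2tq)^pn^{t-p}$ possible code strings. We can efficiently test whether a string is the code of a surviving $z$, by decoding and re-encoding.

In (2), replace the average over $z$ by the average over code strings, multiplied by $2^t(2tq/n)^p$, and give invalid strings the value zero. This is an exact identity.

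There are at most $3^t$ pairs $(S,A)$. With Lemma 12, we obtain an estimator with bound
$$3^t\cdot2^t\Big(\frac{2tq}n\Big)^{p}\cdot16^t(t!)^4\le\Big(96\,t^4\,(2t/\sqrt n)^{1/9}\Big)^t\le\big(192\,n^{-13/900}\big)^t .$$
For large $n$ this is at most $n^{-t/100}$. ∎

### 4.4 Amplifying and derandomizing

Let $\varphi_0$ be the composition of $m=100(C+1)$ independent copies of $\theta$. The closure properties of low matrices give, by induction,
$$P_{\varphi_0}=P_\theta^m=\text{low}+\Gamma_1^m .$$
Summing over the $m-1$ intermediate tuples gives an estimator for $\Gamma_1^m$ with bound
$$n^{(m-1)t}\big(n^{-t-t/100}\big)^m\le n^{-(C+1)t}.$$

The hash functions in $\varphi_0$ have $n^{O(t)}$ seeds in total. It remains to replace the $N=2mdW$ switch bits. Once the hash functions are fixed, computing $\varphi_0x$ adaptively reads at most $k=4mtd\le N$ of these bits. Add dummy reads so that it always reads exactly $k$ distinct bits.

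We use the small-bias construction of [NN, AGHP], in a form whose biases can be computed exactly. Identify the bit positions with distinct elements of $\mathbb F_{2^a}$, where $a=O(\log n)$. For a position $p$, let $Q_p\in\mathbb F_2[X]$ be the polynomial of degree less than $ka$ whose coefficient string is $(1,p,\dots,p^{k-1})$, written in an $\mathbb F_2$-basis. By the Vandermonde determinant, any $k$ of these polynomials are linearly independent.

Choose a uniform $\zeta\in\mathbb F_{2^b}$ and a uniform linear functional $\eta:\mathbb F_{2^b}\to\mathbb F_2$. Set the bit at position $p$ to $\eta(Q_p(\zeta))$. Let $\varphi$ be the resulting permutation.

For a nonempty set $D$ of at most $k$ positions, let $\operatorname{bias}(D)$ be the expectation of $(-1)^{\text{sum of the bits in }D}$. It equals the fraction of $\zeta$ that are roots of the nonzero polynomial $\sum_{p\in D}Q_p$. Hence
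$$\operatorname{bias}(D)=2^{-b}\deg\gcd\Big(\sum_{p\in D}Q_p,\;X^{2^b}-X\Big)\le ka\,2^{-b}.$$
For $b=O(t\log n)$ this is efficient, by repeated squaring.

Fix $x$ and the hash functions. A string of answers $o\in\{0,1\}^k$ efficiently determines the positions $p_1,\dots,p_k$ read and the output tuple. By Fourier expansion, its probability is
$$2^{-k}\Big(1+\sum_{\emptyset\ne A\subseteq[k]}(-1)^{\sum_{j\in A}o_j}\operatorname{bias}(\{p_j:j\in A\})\Big).$$
The leading term is its probability under independent bits.

Average over the hash functions and over $o$, keep only the strings with output $y$, and sum over nonempty $A$. This gives an estimator for $P_\varphi(x,y)-P_{\varphi_0}(x,y)$ with bound $2^kka\,2^{-b}$. Some $b=O(t\log n)$ makes this at most $n^{-(C+1)t}$.

Taking $\Gamma=\Gamma_1^m+P_\varphi-P_{\varphi_0}$ proves Proposition 11. ∎

### 4.5 Recursion on t

We construct $t$-wise uniform lists $\mathcal D_t$, starting from $\mathcal D_0=\{\mathrm{id}\}$. Take $\varphi$ from Proposition 11 with $C=C_0+1$. Take an independent $\delta\in\mathcal D_s$, and put $h=\delta\varphi$.

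Since $\delta^{-1}$ is $s$-wise uniform, $\mathbb E_\delta f(\delta^{-1}y)=\mathbb E_{X_t}f$ for every $f\in U$. Each row of $P_\varphi$ has mean $1/(n)_t$. So the low part cancels, leaving
$$\Pr[hx=y]-\frac1{(n)_t}=\mathbb E_\delta\,\Gamma(x,\delta^{-1}y)-\mathbb E_{y'\in X_t}\Gamma(x,y').$$

This satisfies the hypothesis of Proposition 10, with $|R|\le|\mathcal D_s|n^{O(t)}$ and $\Lambda\le n^{O(t)}$. Let $\mathcal D_t$ be the resulting list. For an absolute constant $C_1$,
$$|\mathcal D_t|\le|\mathcal D_{\lfloor t/3\rfloor}|^2\,n^{C_1t}.$$
By induction, $|\mathcal D_t|\le n^{3C_1t}$. Its seed set is a product of efficiently indexed sets.

Each member has the form $\tau\delta\varphi$. Unrolling the recursion describes it as a composition of $O(1+\log t)$ factors, each efficiently evaluable in both directions.

To compute this description from a seed, make two recursive calls of order $s$. One describes the $\delta$ in $h$, and the other describes the $\delta$ in the estimator. The remaining work uses these descriptions and is efficient. So the total time is $\mathrm{poly}(t,\log n)$.

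### 4.6 Making the members distinct

Write $\mathcal D_t=(h_\sigma)$ and let $a=\lceil\log n\rceil$. Encode $\sigma$ injectively as a polynomial $F_\sigma$ of degree $O(t)$ over $\mathbb F_{2^a}$.

For each polynomial $F$ of degree less than $t$, write the successive values of $F+X^tF_\sigma$ in binary. Let $b_1,\dots,b_{\lfloor n/2\rfloor}$ be the initial bits of this string. Each bit is efficient. For fixed $\sigma$ and uniform $F$, the bits are uniform and $t$-wise independent. The first $O(t\log n)\le\lfloor n/2\rfloor$ bits determine $(\sigma,F)$, by interpolation.

Define $\pi_{\sigma,F}$ by assigning to $2j-1$ and $2j$ the two values $h_\sigma(2j-1)$ and $h_\sigma(2j)$. Assign them in increasing order if $b_j=0$, and in decreasing order otherwise. If $n$ is odd, keep the value $h_\sigma(n)$.

The permutation determines the bits, so all the $\pi_{\sigma,F}$ are distinct. On any $t$ inputs, $\pi_{\sigma,F}$ has the law of $h_\sigma$ composed with independent uniform swaps of the pairs. It is therefore $t$-wise uniform. Evaluation and inversion remain efficient, and there are $n^{O(t)}$ pairs $(\sigma,F)$. This proves Theorem 2. ∎

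## 5. Proof of Theorem 3

Let $C_2\ge2$ be a large integer constant. If $\min(k,v-k)<C_2t$, output all $k$-sets; there are at most $(ev/t)^{C_2t}$. Otherwise, complementing blocks if necessary, assume $C_2t\le k\le v/2$.

Put $Z=\binom vt$, so that $\max(v,2^t)\le Z\le(ev/t)^t$. The exponents in the bounds $Z^{O(1)}$ below do not depend on $C_2$.

Let $\Omega$ be the set of all $k$-subsets of $[v]$. Let $V$ be spanned by the functions $g\mapsto\mathbf 1[S\subseteq g]$ with $|S|\le t$. A set of blocks is a $t$-design exactly when it averages every function in $V$ correctly.

### 5.1 An exact list

The number of blocks $g$ at distance $|g\setminus h|=j$ from a block $h$ is $N_j=\binom kj\binom{v-k}j$.

For $j\le2t\le a$ we have $\binom aj\binom{a-j}{2t-j}=\binom a{2t}\binom{2t}j$. Also $\binom{2t}j$ divides $D:=\operatorname{lcm}(1,\dots,2t)\le2^{O(t)}$. Hence $\binom aj$ divides $\binom a{2t}D$. In particular, every $N_j$ with $j\le2t$ divides
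$$\Lambda=\binom k{2t}\binom{v-k}{2t}D^2\le Z^{O(1)} .$$

Take $I=\{0,\dots,2t\}\times[\Lambda]$. The move $(j,a)$ sends $h$ to the block numbered $a\bmod N_j$ among those at distance $j$ from $h$. Give it the weight
$$w(j,a)=(2t+1)\sum_{l=j}^{2t}(-1)^{l-j}\binom lj\frac{N_l}{\binom vl}.$$
These weights have magnitude and common denominator at most $Z^{O(1)}$.

To verify (1), it suffices to take $F(g)=\mathbf 1[S\subseteq g]$ with $|S|\le2t$. Suppose $S$ has $b$ points in $h$ and $c$ points outside $h$. The mean of $F$ at distance $j$ from $h$ is
$$p(j)=\frac{(k-j)_b\,(j)_c}{(k)_b\,(v-k)_c},$$
a polynomial in $j$ of degree at most $2t$. For uniform $g$ we have $\mathbb E\binom{|g\setminus h|}l=N_l/\binom vl$. Substitute $x=|g\setminus h|$ in Newton's formula
$$p(x)=\sum_{l\le2t}\binom xl\sum_{j\le l}(-1)^{l-j}\binom ljp(j).$$
Taking expectations gives (1).

The space $V$ is the sum of the first $t+1$ eigenspaces of the Johnson scheme. The classical formula for its spherical functions [De] gives
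$$K(u,g)=\sum_{l=0}^t\left[\binom vl-\binom v{l-1}\right]\sum_{j=0}^l\frac{(-1)^j}{N_j}\binom lj\binom{v+1-l}j\binom{|u\setminus g|}j .$$
Here $\binom{|u\setminus g|}j=\sum_S\mathbf 1[S\subseteq u]$, summed over the $j$-sets $S$ disjoint from $g$. So $K(\cdot,g)$ is a combination of such indicators with total absolute coefficient at most $Z^{O(1)}$. Moreover, $\Lambda K$ is integer-valued.

Fix any block $B_0$. Let $h=\gamma B_0$, where $\gamma$ is drawn from the list $G$ in $S_v$ given by Lemma 4. The transition from $h$ to $u$ in Lemma 5 commutes with $S_v$. Hence
$$\Pr[S\subseteq u]=\mathbb E_\gamma\,\phi(\gamma^{-1}S)$$
for a function $\phi$ with values in $[0,1]$.

For $|S|\le t$, Lemma 4 applied to the $|S|$-subsets puts this within $Z\varepsilon$ of its value for uniform $\gamma\in S_v$. For uniform $\gamma$, the block $u$ is uniform. Therefore $|e(g)|\le Z^{O(1)}\varepsilon$.

Choose $\varepsilon=Z^{-O(1)}$ so that $|we|\le1/2$. Compute $\hat e=e$ by enumeration; its denominator divides $2|G||I|\Lambda$. Lemma 5 gives a list of $M\le Z^{O(1)}$ blocks that averages $V$ exactly. Every member is within distance $2t$ of some $\gamma B_0$. Neither $G$ nor $M$ depends on $B_0$.

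### 5.2 Choosing the initial block

Put $\rho=v/k\ge2$ and $y=v/(C_2t)\ge2$. Then
$$\rho^{3k}\ge\binom vk\ge\binom v{C_2t}\ge y^{C_2t},\qquad Z\le(eC_2y)^t\le y^{(3+\log C_2)t}.$$
So, by choosing $C_2$ large, we can make $\rho^k$ exceed any fixed power of $Z$.

Choose a prime $q$ with $\rho^{1/4}<q\le2\rho^{1/4}$. Divide $[v]$ into cells of size $q$, leaving fewer than $q$ points over. A cell is *active* for a block if the block meets it in a nonempty proper subset.

Fix a constant $\eta\in(0,1)$ such that $(e^5\rho/\eta)^\eta\le\rho^{1/8}$ for all $\rho\ge2$, and take $C_2\ge8/\eta$. Call a block *bad* if it has at most $\eta k$ active cells.

Let $H=v\,H_2(k/v)\ge k\log\rho$, where $H_2$ is binary entropy. A bad block is specified by three choices.

1. Its full cells. There are at most $k/q$ of them among at most $v/q$ cells, giving at most $2^{H/q}\le2^{H/2}$ choices.
2. Its active cells, giving at most $(e\rho/\eta)^{\eta k}$ choices.
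3. Its remaining points. These are at most $k$ of the at most $2\eta kq$ points that are left over or lie in active cells. The number of choices is at most
$$(q/2)^k(1+2/q)^{2\eta kq}\le\rho^{k/4}e^{4\eta k}.$$

There are thus at most $2^{H/2}\rho^{3k/8}\le2^{7H/8}$ bad blocks. Since $\binom vk\ge2^H/(v+1)$, their proportion is at most $(v+1)\rho^{-k/8}$. This is less than $1/|G|$ when $C_2$ is large.

For uniform $B_0$, the expected number of $\gamma\in G$ with $\gamma B_0$ bad is therefore less than $1$. Find a $B_0$ with no such $\gamma$ by the method of conditional expectations, deciding its points one at a time. For each $\gamma$, the bad completions of a partial choice can be counted in time $\mathrm{poly}(v)$. To do so, use dynamic programming over the cells, recording the numbers of chosen points and of active cells.

With this $B_0$, every member of the exact list has at least $\eta k-4t\ge\eta k/2$ active cells.

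### 5.3 A simple design

Let $Q=q^\kappa$ be the least power of $q$ exceeding $\sum_{j<t}\binom vj$. Then $Q\le Z^3$.

Consider a member $h_\sigma$ with $a$ active cells. The group $\mathbb F_q^a$ acts by cyclically shifting these cells. Since $q$ is prime, its elements send $h_\sigma$ to distinct blocks. For large $C_2$,
$$q^a\ge\rho^{\eta k/8}\ge MQ^2 .$$
Also $\binom ajq^j\le\binom vj$. So Lemma 6 gives a code of size $Q$ in $\mathbb F_q^a$ with at least $MQ$ cosets. Apply $MQ$ of these cosets to $h_\sigma$ to obtain its candidates, and select disjoint candidates by Lemma 7.

A $t$-set meets at most $t$ cells, and shifting an inactive cell does not change the block. So the probability that a given $t$-set lies in a random block of a candidate equals the corresponding probability when *all* cells of $h_\sigma$ are shifted independently and uniformly.

This last random permutation of $[v]$ is independent of $\sigma$, and therefore preserves exactness of the list. The union of the chosen candidates is thus a simple $t$-design. It has $MQ\le Z^{O(1)}$ blocks, and every step takes time $Z^{O(1)}$. This proves Theorem 3. ∎
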